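\documentclass{article}
\usepackage[margin=1.25in]{geometry}
\usepackage{times,mathtools,amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{\textsc{Theorem}}[section]
\newtheorem{proposition}[theorem]{\textsc{Proposition}}
\newtheorem{lemma}[theorem]{\textsc{Lemma}}
\newtheorem{corollary}[theorem]{\textsc{Corollary}}
\renewcommand{\qedsymbol}{$\blacksquare$}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Hm}{\mathcal H}
\newcommand{\bC}{\mathbf C}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\title{A Unique Continuation Property for Mean Curvature Flow\\ at Noncompact and Singular Shrinkers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
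We show that if a mean curvature flow agrees to infinite order at a point with a self-similarly shrinking flow, then the two coincide near that point at the singular time. The shrinker can be any smooth one of positive reach, in any codimension, or a singular one such as the Simons cone or a cylinder over it. The flow can be any integral Brakke flow converging to the shrinker with multiplicity one. It need not be a graph, and its curvature may blow up at any rate. It follows that the Simons cone singularities of a closed flow have finite order, under a mild condition on its other singularities.
\end{abstract}

\section{Introduction}

Let $\{\mu_t\}_{t\in(-1,0)}$ be an $n$-dimensional integral Brakke flow in the unit ball of $\R^N,$ with $\mu_t(B_\rho(x))\leq\Theta\rho^n$ for all balls. The area measures of a smooth flow that becomes singular at time zero are the main example. We write $\M\subset B_1\times(-1,0]$ for the closure of $\bigcup_{t<0}\spt\mu_t\times\{t\}$ and $M_t$ for its time slices, so that $M_0$ is what remains of the flow at time zero. The \emph{rescaled flow} is
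\begin{align*}
	\nu_s(\,\cdot\,)=e^{ns/2}\mu_{-e^{-s}}(e^{-s/2}\,\cdot\,).
\end{align*}
We assume throughout that $\nu_s$ converges as $s\to\infty$ to the area measure of a shrinker $\Sigma,$ that is, a solution of $\vec H+y^\perp/2=0.$ The tangent flow at the origin is then $\Gamma_t=\sqrt{-t}\,\Sigma,$ with multiplicity one. The speed of the convergence is measured by
\begin{align*}
	E(s)=\left(\int\min\{\dist(y,\Sigma),1\}^2\,e^{-|y|^2/4}\dd\nu_s(y)\right)^{1/2},
\end{align*}
and the convergence has \emph{infinite order} if $E(s)=O(e^{-js})$ for every $j.$

Strehlke \cite{St18} proved that when $\Sigma$ is a sphere, a closed flow converging to infinite order is a shrinking sphere. In terms of the level set equation, this says that the ball is determined by the infinite jet of its arrival time at the maximum. Martin-Hagemayer and Sesum \cite{MHS23} extended the result to compact shrinkers. In both cases the rescaled flow is a graph over all of $\Sigma.$ If $\Sigma$ is noncompact or singular, a closed smooth flow is never such a graph, and the part of it that is not graphical acts on the rest as an unknown source. The known theorems on infinite order convergence to cylinders and to asymptotically conical shrinkers, due to Huang and Zhao \cite{HZ25} and to Song \cite{So26}, avoid this by assuming a global graph.\footnote{Daniels-Holgate and Hershkovits \cite{DHH25a} compare two flows at a compact singularity. Backward uniqueness, in which the final slices are assumed equal, is known through asymptotically conical singularities \cite{DHH25b} and nondegenerate cylindrical ones \cite{DHHS26}.} We are not aware of any such theorem for a singular $\Sigma,$ except when the flow is static.

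We treat two classes of shrinkers, which we call \emph{admissible}:
\begin{enumerate}
	\item[(a)] $\Sigma\subset\R^N$ is smooth, properly embedded and has positive reach, meaning that it has a tubular neighborhood of uniform width;
	\item[(b)] $\Sigma=\bC\times\R^k\subset\R^{n+1},$ where $k\geq0$ and $\bC\subset\R^{m+1}$ is a nonflat area-minimizing hypercone that is smooth away from the origin, strictly stable and strictly minimizing.
\end{enumerate}
Class (a) contains the round cylinders, the embedded compact and asymptotically conical shrinkers, their products with Euclidean spaces, and shrinkers with finitely many conical and cylindrical ends in disjoint directions. Class (b) contains the Simons cone and all other area-minimizing quadratic cones \cite{HS85,Li87}; its definitions are recalled in Section \ref{sec-main}. Singularities modeled on the Simons cone were constructed by Vel\'azquez \cite{Ve94}, and closed examples by Liu \cite{Liu24}.

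In case (a) the normal speed of $\Gamma_t$ is at most $C/\sqrt{-t},$ and in case (b) it is zero. Hence $\Gamma_t$ converges in Hausdorff distance, as $t\to0,$ to a closed cone $\K.$ In case (b) we have $\K=\Sigma.$

\medskip
\begin{theorem}\label{main}
	Suppose $\Sigma$ is admissible and $\nu_s$ converges to $\Sigma$ to infinite order. Then there are $c,\delta>0$ such that $E(s)\leq\exp(-ce^s)$ for large $s,$
	\begin{align*}
		\dist(x,\Gamma_t)\leq e^{-c/|t|}\qquad\text{for }x\in M_t\cap B_\delta\text{ and }-\delta<t<0,
	\end{align*}
	and $M_0\cap B_\delta=\K\cap B_\delta.$
\end{theorem}

For a closed flow the last conclusion is usually impossible. Call $x\in M_0$ \emph{regular} if, in some backward parabolic neighborhood of $(x,0),$ the set $\M$ is a flow of embedded $n$-manifolds that is smooth up to time zero.

\medskip
\begin{corollary}\label{closed}
	Let $n\geq2,$ and suppose the flow is defined in all of $\R^N$ and has bounded support. Let $Z$ be the set of points of $M_0$ that are not regular. Suppose $\Sigma$ is admissible and one of the following holds:
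	\begin{enumerate}
		\item[(i)] $\K$ contains a smooth $n$-dimensional submanifold, and at $\Hm^{n-1}$-almost every point of $Z$ all tangent flows are round spheres or cylinders;
		\item[(ii)] $\Sigma$ is noncompact and $\Hm^1(Z)=0.$
	\end{enumerate}
	Then $\nu_s$ does not converge to $\Sigma$ to infinite order.
\end{corollary}

The estimate behind Theorem \ref{main} also identifies the finite exponential rates. Let $L$ be the linearization of the rescaled flow on the regular part $\Sigma^\circ$ of $\Sigma,$ and let $u(s)$ be the normal field whose graph is $\nu_s.$ It is defined on any compact subset of $\Sigma^\circ$ once $s$ is large.

\medskip
\begin{theorem}\label{mode}
	Suppose $\Sigma$ is admissible and $E(s)=O(e^{-\lambda s})$ for some $\lambda>0$ but not for all. Then the Friedrichs extension of $-L$ has an eigenvalue $\lambda_*>0$ with an eigenvector $\phi\neq0$ such that $e^{\lambda_*s}u(s)\to\phi$ smoothly on compact subsets of $\Sigma^\circ.$ Moreover $e^{\lambda_*s}E(s)$ stays between two positive constants for large $s.$
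\end{theorem}

\emph{Remarks.}

1. Theorem \ref{main} is local, and a local theorem cannot conclude that $M_t=\Gamma_t$ for $t<0$: see the examples in \cite{HZ25}. Its linear counterpart is the fact that a local solution of a parabolic equation which vanishes to infinite order at a point vanishes on the time slice through that point \cite{AV04,EF03}. For static flows in case (b) with $k=1,$ the theorem is due to Sz\'ekelyhidi \cite{Sz21}. For round cylinders, Theorem \ref{mode} is essentially contained in the work of Sun, Wang and Xue \cite{SWX25}, and for the sphere it goes back to Sesum \cite{Se08}.

2. The first condition in Corollary \ref{closed}(i) holds in case (b), and in case (a) when $\Sigma$ has a conical end. The second holds at the first singular time of every closed embedded surface in $\R^3,$ and of every closed embedded hypersurface of entropy less than two. Indeed, off a set of dimension at most $n-2$ some tangent flow splits off $\R^{n-1}$ \cite{Wh97}. At a singular point its cross-section is a circle of multiplicity one, by \cite{BK23} in the first case and \cite{Wh09} in the second, and then all tangent flows there are cylinders \cite{CIM15}.

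3. For a flow in all of $\R^N,$ the hypothesis of Theorem \ref{main} can be read off from Huisken's monotone quantity $F(s)=\int e^{-|y|^2/4}\dd\nu_s.$ It suffices that \emph{one} tangent flow be $\Gamma_t$ with multiplicity one and that $F(s)-F(\infty)=O(e^{-js})$ for every $j.$ To see this, let $0\leq\varphi\leq1$ be Lipschitz and apply Brakke's inequality to $\varphi$ and to $1-\varphi.$ For $s'>s$ this gives
\begin{align*}
	\left|\int\varphi\,e^{-|y|^2/4}\dd(\nu_{s'}-\nu_s)\right|\leq F(s)-F(\infty)+C\operatorname{Lip}(\varphi)\sum_{i\geq0}\big(F(s+i)-F(\infty)\big)^{1/2}.
\end{align*}
Thus $\nu_s$ converges, and the choice $\varphi=\min\{\dist(\cdot,\Sigma),1\}^2$ shows that the order is infinite. Uniqueness of tangent flows at quadratic cones, with no assumption on the rate, was proved by Fang and Han \cite{FH26}.

4. We do not treat higher multiplicity, unstable cones, or convergence slower than every exponential. We also do not remove the condition on $Z$ from Corollary \ref{closed}.

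\section{Proof of Theorem \ref{main}}\label{sec-main}

The proof improves a decay estimate until it is doubly exponential. Suppose that $E\leq e^{-\psi}.$ At time $s$ this gives information only in the ball of radius $(8\psi(s))^{1/2},$ and what lies outside that ball can contribute an error as large as $e^{-\psi}$ itself. The rescaled flow, however, carries information outward by a factor $e^{1/2}$ per unit time. If $\psi$ grows slightly more slowly than $e^s,$ the earlier times therefore control a slightly larger ball, and the error from outside is negligible.\footnote{Enlarging the graphical region by looking back in time is an idea of Colding and Minicozzi \cite{CM15}; see also \cite{SWX25}.} A barrier shows that the error from the singular set is negligible too. We then apply the representation formula that Strehlke used on the sphere, with the spectral cutoff moving along the slope of $\psi.$

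We first fix notation. Constants $C,c>0$ depend only on $\Sigma$ and $\Theta.$ In case (a) we put $\varrho\equiv1$ and $\gamma=0.$ Positive reach bounds the second fundamental form $A$ of $\Sigma,$ and interior estimates for the flow $\Gamma_t$ then bound its derivatives.

In case (b) we write $x=(x',x'')\in\R^{m+1}\times\R^k,$ $r=|x'|$ and $\varrho=\min\{r,1\}.$ Let $\phi_1>0$ be the first eigenfunction of $\Delta+|A|^2$ on the link of $\bC,$ extended to be homogeneous of degree zero. There are numbers $0<\gamma_-\leq\gamma_+$ with sum $m-2$ such that
\begin{align}
	(\Delta_\bC+|A|^2)(r^{-\gamma}\phi_1)=(\gamma-\gamma_-)(\gamma-\gamma_+)\,r^{-\gamma-2}\phi_1 \label{indicial}
\end{align}
for every $\gamma.$ \emph{Strict stability} means that $\gamma_-<\gamma_+.$ Hardt and Simon \cite{HS85} showed that each component of $\R^{m+1}\setminus\bC$ contains a smooth minimal hypersurface which meets every ray in that component exactly once, and transversally. The cone is \emph{strictly minimizing} if each of these two hypersurfaces is, outside a compact set, a normal graph over $\bC$ of height $(c+o(1))r^{-\gamma_-}\phi_1$ with $c>0.$ We fix
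\begin{align*}
	\gamma_-<\gamma<(m-2)/2,
\end{align*}
so that the right side of (\ref{indicial}) is negative.

Let $\|\cdot\|$ be the norm of $L^2(\Sigma^\circ,e^{-|y|^2/4}).$ On normal fields,
\begin{align*}
	Lw=\Delta w-\tfrac12\nabla_{y^T}w+\langle w,A_{ij}\rangle A_{ij}+\tfrac12w.
\end{align*}
For a suitable $C_1,$ and all smooth $w$ with compact support in $\Sigma^\circ,$ we have
\begin{align}
	\|\nabla w\|^2+\|w/\varrho\|^2\leq C\langle(C_1-L)w,w\rangle. \label{hardy}
\end{align}
This is clear in case (a). In case (b), the positive function $\phi=r^{-\gamma}\phi_1$ satisfies $L\phi=(-cr^{-2}+(\gamma+1)/2)\phi,$ so the inequality $\langle-Lw,w\rangle\geq\langle(-L\phi/\phi)w,w\rangle$ bounds $\|w/\varrho\|.$ The bound on $\|\nabla w\|$ follows because $|A|\leq C/\varrho.$ From now on $L$ is the Friedrichs extension and $\A=C_1-L.$ The dual of (\ref{hardy}) is
\begin{align}
	\|\A^{-1/2}f\|\leq C\|\varrho f\|. \label{dual}
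\end{align}

In case (a), $|y^\perp|=2|\vec H|$ is bounded on $\Sigma,$ so there is $R_1\geq1$ with $|y^T|\geq|y|/2$ for $|y|\geq R_1.$ The \emph{core} of $\Sigma$ is $\Sigma\cap\overline B_{R_1+1}$ in case (a) and $\Sigma\cap\{1/2\leq r\leq2,\ |x''|\leq1\}$ in case (b). Call the flow \emph{$\Lambda$-normalized} if it is defined in $B_{10\sqrt\Lambda}\times(-4,0)$ and if, for all $s\geq0,$ the measure $\nu_s$ is a smooth normal graph of multiplicity one and gradient at most $1/100$ in a fixed neighborhood of the core. A translation of $s$ is a parabolic dilation of the flow. By Brakke's regularity theorem \cite{Br78,KT14,To14}, for any given $\Lambda,$ every sufficiently large translation makes the flow $\Lambda$-normalized.

All the nonlinear analysis is contained in the following proposition, which we prove in Section \ref{sec-prop}.

\medskip
\begin{proposition}\label{error}
	There are $\Lambda_0,\beta>0,$ depending only on $\Sigma$ and $\Theta,$ with the following property. Let $\theta\in\{3/4,1\},$ and let $\psi$ be a $C^1$ function on $[0,\infty)$ with
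	\begin{align}
		\psi(0)=\Lambda\geq\Lambda_0,\qquad 0\leq\psi'\leq\psi-\tfrac12\psi^\theta. \label{slope}
	\end{align}
	Put $\Psi=\psi^{2\theta-1}.$ Suppose the flow is $\Lambda$-normalized and $E(s)\leq e^{-\psi(s)}$ for all $s\geq0.$ Then for $s\geq1$:
	\begin{enumerate}
		\item[(1)] Every point of $e^{s/2}M_{-e^{-s}}$ in $B_{2\sqrt\psi}$ is within $e^{-\beta\psi}$ of $\Sigma.$
		\item[(2)] There is a cutoff function $\chi,$ smooth and compactly supported in $\Sigma^\circ$ and $C^1$ in $s,$ which equals one where $|y|\leq2\sqrt\psi$ and $\varrho\geq e^{-\beta\Psi}.$ Over its support, $\nu_s$ is the graph of a normal field $u$ with $|u|\leq e^{-\beta\Psi}.$
		\item[(3)] The field $v=\chi u$ satisfies
		\begin{align*}
			\|v\|\leq2E,\qquad E\leq2\|v\|+e^{-\psi-\beta\Psi},\qquad\|\varrho(\partial_s-L)v\|\leq e^{-\psi-\beta\Psi}.
		\end{align*}
	\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
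Fix $\Lambda\geq\Lambda_0,$ large in terms of $\Sigma$ and $\Theta$ only. For $1\leq\lambda\leq\infty$ let $\psi_\lambda$ solve
\begin{align*}
	\psi_\lambda'=\min\{\lambda,\ \psi_\lambda-\tfrac12\psi_\lambda^{3/4}\},\qquad\psi_\lambda(0)=\Lambda.
\end{align*}
These functions are convex and satisfy (\ref{slope}) with $\theta=3/4.$ They obey $\Lambda+s=\psi_1\leq\psi_\lambda\leq\Lambda e^s$ and increase to $\psi_\infty$ as $\lambda\to\infty.$ Solving the equation gives $\psi_\infty^{1/4}=\frac12+(\Lambda^{1/4}-\frac12)e^{s/4},$ so $\psi_\infty\geq e^s.$

Since the convergence has infinite order, we can translate $s$ so that the flow is $\Lambda$-normalized and
\begin{align}
	E(s)\leq10^{-2}\exp(-e^2\Lambda-s)\qquad\text{for }s\geq0. \label{start}
\end{align}
For finite $\lambda$ put $I(\lambda)=\sup_{s\geq0}e^{\psi_\lambda(s)}E(s).$ Infinite order also implies that $I$ is finite and continuous, because $\psi_\lambda\leq\Lambda+\lambda s.$ By (\ref{start}), $I(1)\leq1/2.$ We claim that $I(\lambda)\leq1$ implies $I(\lambda)\leq1/2.$

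Assume $I(\lambda)\leq1$ and write $\psi=\psi_\lambda.$ On $[0,2]$ we have $e^\psi E\leq10^{-2}$ by (\ref{start}). Let $v$ be given by Proposition \ref{error}, and let $f=(\partial_s-L)v.$ We show below that, for $s\geq2,$
\begin{align}
	e^{\psi(s)}\|v(s)\|\leq e^{\psi(2)}\|v(2)\|+C\int_2^\infty\Big(\psi(s')^{1/2}+|s-s'|^{-1/2}\Big)e^{\psi(s')}\|\A^{-1/2}f(s')\|\dd s', \label{carleman}
\end{align}
with $C$ independent of $\lambda$ and $\Lambda.$ The first term on the right is at most $2\cdot10^{-2}.$ By (\ref{dual}) and the proposition, $e^\psi\|\A^{-1/2}f\|\leq Ce^{-\beta\sqrt\psi}.$ As $\psi(s')\geq\Lambda+s',$ the second term is at most $10^{-2}$ if $\Lambda$ is large. Therefore $e^\psi E\leq6\cdot10^{-2}+e^{-\beta\sqrt\Lambda}\leq1/2,$ which is the claim.

By continuity, $I(\lambda)\leq1/2$ for all $\lambda.$ Letting $\lambda\to\infty$ gives $E\leq e^{-\psi_\infty}\leq\exp(-e^s).$ Now apply the proposition with $\psi=\psi_\infty.$ The ball $B_{2\sqrt\psi}$ contains $B_{2e^{s/2}},$ which is the fixed ball $B_2$ before rescaling. Part (1) gives the distance estimate in that ball and shows that $M_0\cap B_2\subset\K.$ By part (2), the distance from $\Gamma_t\cap B_2$ to $M_t$ tends to zero uniformly, so $\K\cap B_2\subset M_0.$ Undoing the dilation proves the theorem.

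It remains to prove (\ref{carleman}). Fix $s\geq2,$ put $\ell=\psi'(s),$ and let $\Pi$ be the spectral projection of $-L$ onto $(-\infty,\ell].$ Then
\begin{align*}
	v(s)=e^{(s-2)L}(1-\Pi)v(2)+\int_2^se^{(s-s')L}(1-\Pi)f(s')\dd s'-\int_s^\infty e^{(s-s')L}\Pi f(s')\dd s'.
\end{align*}
Here the equation for $(1-\Pi)v$ has been solved forward from time $2.$ The equation for $\Pi v$ has been solved backward from infinity, which is allowed because $L\Pi$ is bounded and $e^{\ell s'}\|v(s')\|\leq2e^{\ell s'}E(s')\to0.$

Convexity gives $e^{\ell(s'-s)}\leq e^{\psi(s')-\psi(s)}$ for every $s'.$ With $s'=2$ this bounds the first term. For $s'\geq s$ we have $\ell\leq\psi(s'),$ so
\begin{align*}
	\|\A^{1/2}e^{(s-s')L}\Pi\|\leq(C_1+\ell)^{1/2}e^{\ell(s'-s)}\leq C\psi(s')^{1/2}e^{\psi(s')-\psi(s)},
\end{align*}
which bounds the third term. For the second, let $s'<s$ and $\xi\geq\ell,$ and put $\tau=\min\{1,s-s'\}.$ We have $\psi'\leq\xi$ on $[s',s]$ and $\psi'\leq e\psi(s')$ on $[s',s'+\tau].$ Hence
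\begin{align*}
	(C_1+\xi)^{1/2}e^{-\xi(s-s')}&\leq(C_1+\xi)^{1/2}e^{-\tau(\xi-e\psi(s'))_+}\,e^{\psi(s')-\psi(s)}\\
	&\leq C\big(\psi(s')^{1/2}+\tau^{-1/2}\big)e^{\psi(s')-\psi(s)}.
\end{align*}
By the spectral theorem, this bounds $\|\A^{1/2}e^{(s-s')L}(1-\Pi)\|,$ and (\ref{carleman}) follows.
\end{proof}

\section{Proof of Proposition \ref{error}}\label{sec-prop}

The four lemmas of this section compare an arbitrary integral Brakke flow, with area ratios at most $\Theta,$ to $\Gamma_t$ at times $t\in[-3,-1/2].$ All the parabolic cylinders that appear are assumed to lie in this time range and in the domain of the flow. We write
\begin{align*}
	d(x,t)=\dist(x,\Gamma_t),\qquad D=\min\{d,1\},\qquad Q_h(x,t)=B_h(x)\times(t-h^2,t].
\end{align*}
The function $d$ is Lipschitz in $t,$ and $D\leq\varrho.$ For an $n$-plane $P,$ let $\nabla^P$ be the component of the gradient in $P,$ and let $\Box_P=\partial_t-\tr_P\nabla^2.$

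We use two standard facts about a point $(x,t)\in\M.$ The first is the \emph{mean value inequality}. If $w\geq0,$ $w^2$ is smooth, and $\Box_Pw^2\leq\sigma^{-2}w^2-|\nabla^Pw|^2$ in $Q_\sigma(x,t)$ for all $P,$ then
\begin{align}
	w(x,t)^2\leq C\sigma^{-n-2}\iint_{Q_\sigma(x,t)}w^2\dd\mu_{t'}\dd t'. \label{mv}
\end{align}
The case $w=1$ is the lower bound for the mass near a point of the support.\footnote{See \cite[Chapter 4]{Ec04}. If $\zeta$ is a cutoff equal to one on $Q_{\sigma/2},$ then $\Box_P(e^{(t-t')/\sigma^2}w^2\zeta^2)$ is at most $C\sigma^{-2}w^2,$ and it is nonpositive on $Q_{\sigma/2}.$ Huisken's weighted monotonicity formula gives (\ref{mv}), since the Gaussian density is at least one on $\M.$} The second is the \emph{maximum principle}. If $f$ is smooth and its restriction to $\M\cap\{t'\leq t\}$ has a local maximum at $(x,t),$ then there is an $n$-plane $P$ with $\nabla^Pf=0$ and $\Box_Pf\geq0$ at $(x,t).$\footnote{See \cite{AS96}. If not, then $\Box_Pf<C'|\nabla^Pf|^2$ near $(x,t)$ for all $P$ and some $C'.$ After making the maximum strict, apply Brakke's inequality to $(f-f(x,t)+\epsilon)_+^4$ with $\epsilon$ small. This shows that the flow has no mass just before $(x,t),$ contrary to (\ref{mv}).}

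There is $c_0\in(0,1)$ such that, wherever $d<c_0\varrho,$ the function $d^2$ is smooth and
\begin{align}
	\Box_Pd^2\leq C\varrho^{-2}d^2-|\nabla^Pd|^2\qquad\text{for all }P. \label{dist}
\end{align}
Indeed, let $e_i$ and $\kappa_i=O(1/\varrho)$ be the principal directions and curvatures of $\Gamma_t$ at the nearest point, with respect to the normal $\nabla d.$ The Hessian of $d^2$ has eigenvalue $2$ on the normal space and eigenvalue $2d\kappa_i/(1+d\kappa_i)$ on $e_i,$ while $\partial_td^2=2d\sum\kappa_i.$ Identify $P$ with the projection onto it, and put $\vartheta^2=\sum(1-|Pe_i|^2)\geq|\nabla^Pd|^2.$ Then
\begin{align*}
	\Box_Pd^2=-2\vartheta^2+2d\sum_i\kappa_i\,\frac{d\kappa_i+1-|Pe_i|^2}{1+d\kappa_i}\leq-(2-Cd/\varrho)\vartheta^2+C\varrho^{-2}d^2.
\end{align*}

Near the singular set, the coefficient $\varrho^{-2}$ in (\ref{dist}) has the wrong sign. The first lemma replaces $d$ by a function for which the sign is reversed. It is the only place where strict minimality is used.\footnote{Barriers built from the Hardt--Simon hypersurfaces were used to rule out concentration along the singular set of a stationary varifold by Sz\'ekelyhidi \cite{Sz21}. We borrow that idea, with a different construction.}

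\medskip
\begin{lemma}\label{barrier}
	There is a continuous function $a(x,t)$ with values in $[0,1]$ and
	\begin{align}
		cD^{1+\gamma}\leq cD\varrho^\gamma\leq a\leq CD\varrho^\gamma \label{size}
	\end{align}
	that has the following property. Suppose $G$ is smooth near $(x,t)\in\M,$ that $0<a(x,t)<1,$ and that the restriction of $ae^{-G}$ to $\M\cap\{t'\leq t\}$ has a local maximum at $(x,t).$ Then at this point
	\begin{align}
		\partial_tG+c\varrho^{-2}\leq C\big(1+|\nabla G|^2+|\nabla^2G|\big). \label{touch}
	\end{align}
\end{lemma}
\begin{proof}
In case (a) take $a=\min\{d/c_0,1\}.$ The maximum principle, applied to $\log d-G,$ gives a plane with $\nabla^P\log d=\nabla^PG$ and
\begin{align*}
	\Box_PG\leq\Box_P\log d=\frac{\Box_Pd^2}{2d^2}+2|\nabla^P\log d|^2\leq C+2|\nabla G|^2.
\end{align*}
This is (\ref{touch}), since $\varrho=1.$

In case (b) we first work in a component $\Omega$ of $\R^{m+1}\setminus\bC.$ Call a smooth function $T,$ homogeneous of degree $1+\gamma,$ \emph{strict} on a conical subset of $\Omega$ if there
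\begin{align}
	c\,dr^\gamma\leq T\leq Cdr^\gamma,\qquad|\nabla T|\geq cr^\gamma,\qquad|\nabla^2T|\leq Cr^{\gamma-1},\qquad\tr_{(\nabla T)^\perp}\nabla^2T\geq cr^{-2}T. \label{strict}
\end{align}
Near $\bC,$ write points of $\Omega$ as $p+z\mathbf n(p)$ with $p\in\bC$ and $z>0,$ and put $T_2=z|p|^\gamma/\phi_1(p).$ The level sets of $T_2$ are the graphs of the multiples $w$ of $|p|^{-\gamma}\phi_1.$ Their mean curvature is $-(\Delta_\bC+|A|^2)w+O(w^2/r^3),$ which by (\ref{indicial}) is at least $cw/r^2$ when $w/r$ is small. So $T_2$ is strict on $\{z\leq z_1|p|\}$ for some $z_1>0.$

Let $S$ be the Hardt--Simon hypersurface in $\Omega,$ and let $T_0$ be the function of degree $1+\gamma$ that equals one on $S.$ Since $\gamma>\gamma_-,$ strict minimality gives $T_2\to\infty$ at infinity on $S.$ By homogeneity, $T_2/T_0\to\infty$ as $z/|p|\to0.$ Choose first $B>0$ and then $z_2<z_1$ so that
\begin{align*}
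	BT_0>2T_2\quad\text{on }\{z=z_1|p|\},\qquad T_2>2BT_0\quad\text{on }\{z=z_2|p|\}.
\end{align*}
Take a compact smooth domain in $S$ whose interior contains $S\setminus\{z<z_2|p|\}.$ Orient $S$ so that $x\cdot\mathbf n>0.$ This function is a positive Jacobi field, so the Dirichlet problem $(\Delta_S+|A|^2)w=-1$ is solvable on the domain. For small $\epsilon>0$ the normal graph of $\epsilon w$ has positive mean curvature and is still a radial graph. The function $T_1$ of degree $1+\gamma$ that equals one on it is then strict on $\Omega\setminus\{z<z_2|p|\},$ and $T_0/2<T_1<2T_0$ there.

Define $T=T_2$ for $z\leq z_2|p|,$ $T=\max\{T_2,BT_1\}$ for $z_2\leq z/|p|\leq z_1,$ and $T=BT_1$ in the rest of $\Omega.$ Do the same in the other component, put $T=0$ on $\bC,$ and extend $T$ to be independent of $x''.$ Then $T$ is continuous, and off $\Sigma$ it is locally a maximum of smooth functions satisfying (\ref{strict}). Put
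\begin{align*}
	a=\min\{(1+r^2)^{-\gamma/2}T,\ 1\}.
\end{align*}
This satisfies (\ref{size}).

At the point $(x,t)$ of the lemma, let $\widetilde T$ be a smooth piece that realizes the maximum defining $T,$ and let $\widetilde G=G+\frac\gamma2\log(1+r^2).$ Then $\log\widetilde T-\widetilde G$ also has a local maximum. The maximum principle gives a hyperplane $P$ with $\nabla^P\widetilde T=\widetilde T\,\nabla^P\widetilde G$ and
\begin{align*}
	\Box_P\widetilde G\leq-\widetilde T^{-1}\tr_P\nabla^2\widetilde T+|\nabla^P\widetilde G|^2.
\end{align*}
The sine of the angle between $P$ and $(\nabla\widetilde T)^\perp$ is $|\nabla^P\widetilde T|/|\nabla\widetilde T|.$ Hence (\ref{strict}) gives
\begin{align*}
	\widetilde T^{-1}\tr_P\nabla^2\widetilde T\geq cr^{-2}-Cr^{-1}|\nabla\widetilde G|\geq\tfrac c2r^{-2}-C|\nabla\widetilde G|^2.
\end{align*}
The first two derivatives of $\widetilde G-G$ are bounded and $r^{-2}\geq\varrho^{-2}-1,$ so (\ref{touch}) follows.
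\end{proof}

The next lemma shows that distance cannot concentrate at the singular set. It has no smallness hypothesis.

\medskip
\begin{lemma}\label{sup}
	If $h\leq1,$ then
	\begin{align*}
		\sup_{\M\cap Q_{h/2}(x_0,t_0)}a^2\leq Ch^{-n-2}\iint_{Q_h(x_0,t_0)}D^2\dd\mu_t\dd t.
	\end{align*}
\end{lemma}
\begin{proof}
Put $\zeta=(1-h^{-2}(|x-x_0|^2+t_0-t))_+$ and $q=(n+2)/2.$ Let $(x,t)$ maximize $a\zeta^q$ on $\M\cap\{t\leq t_0\}.$ We may assume that the maximum is positive. Put $\sigma=\epsilon h\zeta(x,t),$ with $\epsilon$ a small constant, so that $Q_\sigma(x,t)\subset Q_h(x_0,t_0).$ We claim that
\begin{align}
	D(x,t)^2\leq C\sigma^{-n-2}\iint_{Q_\sigma(x,t)}D^2\dd\mu_{t'}\dd t'. \label{claim}
\end{align}
If $d(x,t)\geq4\sigma,$ then $D\geq D(x,t)/2$ on $Q_\sigma(x,t),$ and (\ref{claim}) follows from (\ref{mv}) with $w=1.$ If $d(x,t)<4\sigma,$ then $a(x,t)<1.$ Applying (\ref{touch}) with $G=-q\log\zeta$ gives $\varrho(x)\geq ch\zeta(x,t)=c\sigma/\epsilon.$ For small $\epsilon,$ it follows that $d<c_0\varrho$ throughout $Q_\sigma(x,t)$ and that the coefficient in (\ref{dist}) is at most $\sigma^{-2}$ there. Now (\ref{claim}) follows from (\ref{mv}) with $w=d.$

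Multiply (\ref{claim}) by $\zeta(x,t)^{2q}.$ The lemma follows because $a\leq CD$ and $\zeta\geq1/2$ on $Q_{h/2}(x_0,t_0).$
\end{proof}

The third lemma carries smallness forward in time, with a Gaussian error.

\medskip
\begin{lemma}\label{forward}
	There are $\alpha_0,J_0>0$ and $\tau\in(0,1/2)$ with the following property. If $J\geq J_0,$ $0<\alpha\leq\alpha_0$ and $a\leq\alpha$ on $M_{t_0}\cap B_J(x_0),$ then
	\begin{align*}
		a(x_0,t)\leq C\alpha+e^{-cJ^2}\qquad\text{whenever }(x_0,t)\in\M\text{ and }t_0\leq t\leq t_0+\tau.
	\end{align*}
\end{lemma}
\begin{proof}
Let $X=\M\cap(\overline B_{J-1}(x_0)\times[t_0,t_0+\tau]).$ We first check that $a<1$ on $X.$ If $a(x,t)=1,$ then $d(x,t)\geq c_2$ for a constant $c_2\in(0,1).$ When $\alpha_0$ and $\tau$ are small, (\ref{size}) shows that $B_{c_2/2}(x)$ misses $M_{t_0}.$ Comparison with a shrinking sphere then shows that $x\notin M_t.$

For constants $C_2$ and $\kappa\geq1,$ put
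\begin{align*}
	b=\exp\Big(\kappa\big((1+|x-x_0|^2)^{1/2}-J+1\big)+C_2\kappa^2(t-t_0)\Big),\qquad g=\alpha e^{C_2(t-t_0)}+b,
\end{align*}
and $G=\log g.$ Then $|\nabla G|^2+|\nabla^2G|\leq C\kappa^2b/g,$ while $\partial_tG\geq\frac12C_2(1+\kappa^2b/g).$ Fix $C_2$ so large that (\ref{touch}) fails everywhere. Then $a/g$ cannot have a positive maximum on $X$ away from the parabolic boundary. On that boundary $a\leq g,$ because $g\geq\alpha$ at time $t_0$ and $g\geq1$ on the side. Hence $a\leq g$ on $X.$ With $\kappa=J/(4C_2)$ and $J_0$ large, we get $b(x_0,t)\leq e^{-\kappa J/4}.$
\end{proof}

The last lemma spreads multiplicity one sideways. In it, \emph{graphical} means equal to a smooth normal graph over $\Gamma$ with multiplicity one and gradient at most $1/10.$

\medskip
\begin{lemma}\label{graph}
	There is $\epsilon\in(0,1)$ with the following property. Let $x_0,x_1\in\Gamma_t,$ $0<\sigma\leq\epsilon\varrho(x_1)$ and $|x_0-x_1|\leq\sigma/4,$ and put $\mathcal I=(t-\sigma^2,t+\sigma^2).$ Suppose the flow is graphical in $B_{\sigma/8}(x_0)\times\mathcal I$ and that
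	\begin{align*}
		\omega:=\sup\{d(x,t'):(x,t')\in\M\cap(B_\sigma(x_1)\times\mathcal I)\}\leq\epsilon\sigma.
	\end{align*}
	Then the flow is graphical in $B_{\sigma/2}(x_1)\times(t-\sigma^2/4,t+\sigma^2/4),$ and its height satisfies $|u|+\sigma|\nabla u|+\sigma^2|\nabla^2u|\leq C\omega$ at $(x_1,t).$
\end{lemma}
\begin{proof}
Take a sequence of flows satisfying the hypotheses with $\epsilon\to0,$ and dilate so that $\sigma=1.$ A subsequence converges to an integral Brakke flow supported in a static $n$-plane. For almost every time, the mean curvature of the limit is perpendicular to that plane \cite{Br78}, so the limit has constant multiplicity in the unit ball by the constancy theorem. This multiplicity is one, as we see from the smaller ball. By Brakke's regularity theorem the convergence is smooth on compact subsets of the open cylinder, and this proves the first assertion. The height is a difference of two smooth graphical solutions with bounded geometry at scale $\sigma,$ so the second assertion follows from interior Schauder estimates.
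\end{proof}

\begin{proof}[Proof of Proposition \ref{error}]
Fix $s\geq1,$ and write $\psi$ and $\Psi$ for their values at $s.$ We apply the lemmas to the parabolic dilation $\mu^s$ of the flow for which $\mu^s_{-1}=\nu_s.$ Thus $\mu^s_t$ is the dilation of $\nu_{s-\log(-t)}$ by $\sqrt{-t}.$ Since $\psi\leq\Lambda e^s,$ this flow is defined in $B_{10\sqrt\psi}.$ We take $\Lambda_0$ so large that powers of $\psi$ are absorbed by factors of the form $e^{-c\Psi}.$

\emph{Step 1: the local size of the flow.} Put $h=1/\psi.$ For $|y|\leq4\sqrt\psi,$ let $U(y)$ be the supremum of $a$ over the part of the support of $\mu^s$ in $B_{h/4}(y)\times\{|t+1|\leq h^2/16\},$ or zero if that part is empty. On $B_h(y)\times\{|t+1|\leq h^2\}$ the function $|x|^2/|t|$ differs from $|y|^2$ by at most $C.$ Lemma \ref{sup} therefore gives
\begin{align*}
	U(y)^2e^{-|y|^2/4}\leq Ch^{-n-2}\int_{-1-h^2}^{-1+h^2}\int_{B_h(y)}D^2e^{-|x|^2/4|t|}\dd\mu^s_t\dd t.
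\end{align*}
At these times the integral over all $x$ is at most $CE(s-\log(-t))^2\leq Ce^{-2\psi},$ by (\ref{slope}). So if $\pi$ is any measure on $B_{4\sqrt\psi}$ that gives mass at most $V$ to each ball of radius $h,$ Fubini's theorem yields
\begin{align}
	\int U^2e^{-|y|^2/4}\dd\pi\leq CV\psi^ne^{-2\psi}. \label{average}
\end{align}
A point mass gives
\begin{align}
	U(y)\leq C\psi^{n/2}e^{-\psi+|y|^2/8}, \label{point}
\end{align}
and part (1) follows from this and (\ref{size}). This step applies equally at any rescaled time greater than $1/2.$

\emph{Step 2: smallness past the radius $R_0=(8\psi)^{1/2}.$} Let $\tau$ be as in Lemma \ref{forward}, and put $q=1+\tau/2$ and $s_-=s-\log q.$ By (\ref{slope}), the derivative of $e^{-s}\psi(s)$ is at most $-\frac12e^{-s}\psi(s)^\theta,$ and $\psi(s_-)\geq\psi/q.$ Hence
\begin{align}
	q\psi(s_-)\geq\psi+c\psi^\theta. \label{gain}
\end{align}
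Put $J=c_1\psi^{\theta-1/2},$ where $c_1$ is a small constant. If $|x|\leq R_0+3J,$ then $|x|^2/8\leq\psi+Cc_1\psi^\theta.$ For small $c_1,$ (\ref{gain}) then shows that $y=x/\sqrt q$ satisfies
\begin{align*}
	|y|^2/8-\psi(s_-)\leq-c\psi^\theta.
\end{align*}
By (\ref{point}) at the time $s_-,$ together with (\ref{size}), we have $a\leq e^{-c\psi^\theta}$ on the support of $\mu^s$ at time $-q$ in $B_{R_0+3J}.$ Since $J^2=c_1^2\Psi$ and $\Psi\leq\psi^\theta,$ Lemma \ref{forward} gives $a\leq e^{-c\Psi}$ on the support in $B_{R_0+2J}\times\{|t+1|\leq\tau/2\}.$

Put $R=R_0+J$ and $\eta=e^{-c_3\Psi}.$ For a small enough constant $c_3$ we have shown, using (\ref{size}) once more, that
\begin{align}
	a\leq\eta^{2\gamma+5}\quad\text{and}\quad d\leq\eta^2\qquad\text{on the support in }B_{R+J}\times\{|t+1|\leq\tau/2\}. \label{small}
\end{align}
The radius $R$ satisfies $R+2\leq4\sqrt\psi$ and
\begin{align}
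	(R-1)^2/4\geq2\psi+c\psi^\theta. \label{radius}
\end{align}

\emph{Step 3: the flow is a graph.} Let $y\in\Sigma$ with $|y|\leq R+1$ and $\varrho(y)\geq\eta.$ It can be joined to the core by a path in $\Sigma\cap\overline B_{R+2}\cap\{\varrho\geq\eta\}$ of length at most $CR.$ In case (a), follow the field $-y^T.$ In case (b), move $x'$ radially until $r=1,$ and then move $x''$ to zero. Put $\sigma=\epsilon\eta/2,$ with $\epsilon$ from Lemma \ref{graph}. Choose points $y_0,\dots,y_p=y$ on the path, with $y_0$ in the core, $|y_{i+1}-y_i|\leq\sigma/10$ and $p\leq CR/\sigma.$

We claim that $\mu^s$ is graphical in $B_{\sigma/2}(\sqrt{-t}\,y_i)$ at time $t$ whenever $|t+1|\leq(p+1-i)\sigma^2.$ All these times lie well inside the interval in (\ref{small}), because $(p+1)\sigma^2\leq CR\sigma$ is small. The claim holds for $i=0$ by normalization. In a time $\sigma^2$ the point $\sqrt{-t}\,y_i$ moves by at most $CR\sigma^2\leq\sigma/4.$ So the claim for $i,$ together with (\ref{small}), gives the hypotheses of Lemma \ref{graph} with $x_0=\sqrt{-t}\,y_i$ and $x_1=\sqrt{-t}\,y_{i+1},$ and the claim for $i+1$ follows.

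Thus $\nu_s$ is the graph of a normal field $u$ over $\{|y|\leq R+1,\ \varrho\geq\eta\}.$ By Lemma \ref{graph} and (\ref{size}),
\begin{align}
	|u|+\eta|\nabla u|+\eta^2|\nabla^2u|\leq C\eta^{-\gamma}U,\qquad U\leq\eta^{2\gamma+5}. \label{height}
\end{align}
On this region $|\nabla^jA|\leq C\eta^{-1-j}$ for $j\leq1.$ The equation of the rescaled flow for a normal graph therefore has the form $\partial_su=Lu+\mathcal N,$ where
\begin{align}
	|\mathcal N|\leq C(1+|y|)\,\eta^{-1}\big(\eta^{-1}|u|+|\nabla u|+\eta|\nabla^2u|\big)^2\leq CR\eta^{-3-2\gamma}U^2\leq\eta U. \label{nonlin}
\end{align}

\emph{Step 4: cutting off.} Let $\chi=\chi_0(|y|-R)\,\chi_1(\varrho/\eta),$ where $\chi_0$ decreases smoothly from one to zero on $[0,1]$ and $\chi_1$ increases smoothly from zero to one on $[1,2].$ In case (a) the second factor is one. This cutoff satisfies part (2) if $\beta<c_3.$ Put $v=\chi u.$ Then
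\begin{align*}
	(\partial_s-L)v=\chi\mathcal N+\big(\partial_s\chi-\Delta\chi+\tfrac12y^T\cdot\nabla\chi\big)u-2\nabla_{\nabla\chi}u.
\end{align*}
By (\ref{slope}), $|R'|$ and $|\eta'/\eta|$ are at most $C\psi.$ So (\ref{height}) bounds the last two terms by $C\eta^{-2-\gamma}U\leq1.$ They are supported where $R\leq|y|\leq R+1$ or, in case (b), where $\eta\leq r\leq2\eta.$

In case (b), the part of a unit ball where $r\leq\rho\leq1$ can be covered by $C\rho^{-k}$ balls of radius $2\rho.$ Its mass, for either $\Sigma$ or $\nu_s,$ is therefore at most $C\rho^{n-k}=C\rho^m.$ Apply (\ref{average}) to the area measure of $\Sigma$ and to its restriction to $\{r\leq2\eta\}.$ With (\ref{nonlin}), this gives
\begin{align*}
	\|\varrho(\partial_s-L)v\|^2\leq C\big(\eta^2+\eta^{m-2-2\gamma}\big)\psi^ne^{-2\psi}+CR^ne^{-R^2/4},
\end{align*}
where the power $\eta^{m-2-2\gamma}$ is absent in case (a). Since $m-2-2\gamma>0,$ this and (\ref{radius}) prove the last inequality in part (3).

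Finally we compare $E$ with $\|v\|.$ On the graph the distance to $\Sigma$ is $|u|.$ By (\ref{height}), the Gaussian area elements of the graph and of $\Sigma$ differ by a factor of at most two, and so $\|v\|\leq2E.$ By (\ref{small}), every point of $\spt\nu_s$ with $|y|\leq R-1$ and $\varrho\geq3\eta$ lies on the graph over $\{\chi=1\}.$ These points contribute at most $2\|v\|^2$ to $E^2.$ The region $|y|\geq R-1$ contributes at most $CR^ne^{-(R-1)^2/4}.$

The remaining region occurs only in case (b), and there $D\leq Cr^{-\gamma}U.$ Summing the mass bound over dyadic values of $\rho$ shows that the restriction of $r^{-2\gamma}\nu_s$ to $\{0<r\leq3\eta\}$ gives mass at most $C\eta^{m-2\gamma}$ to each unit ball. By (\ref{average}), this region contributes at most $C\eta^{m-2\gamma}\psi^ne^{-2\psi}.$ Together with (\ref{radius}), these bounds give $E\leq2\|v\|+e^{-\psi-\beta\Psi}$ for a small $\beta>0.$
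\end{proof}

\section{Proofs of Corollary \ref{closed} and Theorem \ref{mode}}

The corollary follows by analytic continuation along the final slice. We use the fact that a smooth mean curvature flow is real analytic in space, up to and including its final time \cite{Fr58}. In particular, $M_0$ is an analytic submanifold near each regular point.

\begin{proof}[Proof of Corollary \ref{closed}]
Let $Z'\subset Z$ be the set of points at which all tangent flows are round spheres or cylinders. In both cases $\Hm^{n-1}(Z\setminus Z')=0.$ If $x\in Z',$ the lower mass bound (\ref{mv}) shows that every blow-up limit of $M_0$ at $x$ lies in the axis of a tangent flow, which has dimension less than $n.$ Consequently,
\begin{align}
	\text{if $W$ is a smooth $n$-manifold through $x\in Z',$ then $M_0\cap W$ has density zero in $W$ at $x.$} \label{thin}
\end{align}

Suppose the convergence has infinite order, so that $M_0\cap B_\delta=\K\cap B_\delta$ by Theorem \ref{main}. This set contains a regular point $x_1\neq0.$ In case (ii), this is because the cone $\K$ contains a ray. In case (i), the set contains a smooth $n$-manifold, which misses $Z'$ by (\ref{thin}), and so almost all of its points are regular.

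Near $x_1,$ the cone $\K$ is thus an analytic $n$-manifold. Let $W$ be the full cone over a small connected patch of its link around $x_1/|x_1|.$ This is an unbounded connected analytic submanifold. Let $W_0$ be the set of points of $W$ that are regular and near which $M_0$ coincides with $W.$ It is open in $W,$ nonempty and bounded.

A boundary point of $W_0$ in $W$ belongs to $M_0.$ It cannot be regular, since two analytic $n$-manifolds through a point that share open pieces arbitrarily close to it coincide near it. So the boundary of $W_0$ lies in $Z.$ By (\ref{thin}), the measure-theoretic boundary of $W_0$ lies in $Z\setminus Z'$ and is therefore $\Hm^{n-1}$-null. By Federer's criterion \cite[4.5.11]{Fe69}, $W_0$ has zero perimeter in $W.$ As $W$ is connected, either $W_0$ or its complement has measure zero. This is impossible, because $W_0$ is open, nonempty and bounded.
\end{proof}

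\begin{proof}[Proof of Theorem \ref{mode}]
The spectrum of $L$ is discrete. Indeed, integrating the identity $(\Delta-\frac12\nabla_{y^T})|y|^2=2n-|y|^2$ against $|w|^2$ gives Ecker's inequality $\||y|w\|\leq C(\|w\|+\|\nabla w\|).$ With (\ref{hardy}) and Rellich's theorem, this shows that the form domain embeds compactly in $L^2.$

Let $\lambda_*\in(0,\infty)$ be the supremum of those $\lambda$ for which $E=O(e^{-\lambda s}).$ Choose $\lambda<\lambda_*<\lambda'<(1+\beta)\lambda$ so that $-L$ has no eigenvalue in $(\lambda_*,\lambda'].$ Put $\Lambda=\max\{\Lambda_0,2\lambda\}$ and $\psi=\Lambda+\lambda s.$ After a translation of $s,$ the flow is $\Lambda$-normalized and $E\leq e^{-\psi}.$ Proposition \ref{error} with $\theta=1,$ together with (\ref{dual}), gives
\begin{align*}
	\|\A^{-1/2}(\partial_s-L)v\|=O(e^{-(1+\beta)\lambda s}),\qquad\tfrac12\|v\|\leq E\leq2\|v\|+O(e^{-(1+\beta)\lambda s}).
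\end{align*}
By Duhamel's formula, the projection of $v$ onto the eigenvalues above $\lambda'$ is $O(e^{-\lambda's}).$ Each of the finitely many remaining coefficients, with eigenvalue $\lambda_i\leq\lambda_*,$ has the form $b_ie^{-\lambda_is}+O(e^{-\lambda's}).$ The definition of $\lambda_*$ forces $b_i=0$ when $\lambda_i<\lambda_*.$ Hence
\begin{align*}
	\|v(s)-e^{-\lambda_*s}\phi\|=O(e^{-\lambda's})
\end{align*}
for some $\phi$ with $-L\phi=\lambda_*\phi.$ If $\phi$ were zero, then $E$ would be $O(e^{-\lambda's}),$ contrary to the definition of $\lambda_*.$ So $\phi\neq0,$ and the two-sided bound on $E$ follows. On a fixed compact subset of $\Sigma^\circ$ we have $v=u$ for large $s,$ and interior parabolic estimates make the convergence of $e^{\lambda_*s}u$ smooth there.
\end{proof}

\end{document}
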